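\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\vp}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Smooth models and higher inverse entropies]{A smooth Krieger theorem and higher inverse entropies for endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which non-invertible ergodic systems occur as invariant measures of smooth maps. For every $q\ge2$ we construct a single $C^\infty$ map of $\mathbb T^2$, of topological entropy $\log q$, which contains an isomorphic copy of every ergodic endomorphism of entropy less than $\log q$. This extends the theorems of Krieger and of Lind and Thouvenot to endomorphisms of positive inverse entropy, which have no one-sided symbolic model over a finite alphabet. Next we introduce a sequence of isomorphism invariants, the higher inverse entropies, by following several prehistories of one point. For smooth systems with finite Lyapunov exponents, their limit is at most the dimension of the measure times the strongest contraction rate, with equality under an irreducibility condition. We then give an exact two-to-one endomorphism of entropy $\log4$ which has no model by a $C^{1+\alpha}$ local diffeomorphism or by a polynomial map, in any dimension and for any invariant measure. Finally we obtain volume-preserving Anosov endomorphisms of $\mathbb T^d$ with no absolutely continuous $C^2$ model in dimension less than $d$.
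\end{abstract}

\textbf{2020 MSC}: 37A35; 37A05; 37C40; 37C45; 37D25.

\textbf{Keywords}: Non-invertible maps; smooth realization; ergodic universality; inverse entropy; folding entropy; Lyapunov exponents; dimension of measures.

\section{Introduction}

Let $T$ be an ergodic endomorphism of a Lebesgue probability space $(X,\mathcal B,\mu)$. A \textbf{model} of $T$ is a map $f$ with an invariant Borel probability $\nu$, possibly singular, such that $(f,\nu)$ and $(T,\mu)$ are isomorphic. Manifolds will be compact and without boundary. We view the natural extension $(\widehat X,\hat\mu,\hat T)$ as the space of orbits $\hat x=(x_t)_{t\in\mathbb Z}$, $x_{t+1}=Tx_t$, and call $\hat x$ a prehistory of $x_0$. Ruelle's folding entropy $F_T(\mu)$ is the conditional entropy of $x_{-1}$ given $x_0$ (\cite{Ru}). Mihailescu and Munteanu introduced in \cite{MM} the \textbf{inverse entropy} $h_T^-(\mu)$, an isomorphism invariant defined along single prehistories. They proved that
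$$h^-_T(\mu)=h_T(\mu)-F_T(\mu)$$
when $T$ is injective on the atoms of a finite partition, and they related it to the negative Lyapunov exponents of smooth maps.

For invertible systems, entropy is the only obstruction to the existence of models. Krieger \cite{Kr} embedded every ergodic automorphism of entropy less than $\log q$ in the two-sided $q$-shift. Lind and Thouvenot \cite{LT} replaced the shift by a hyperbolic automorphism of $\mathbb T^2$, and Quas and Soo \cite{QS} proved the same universality for all toral automorphisms. Requiring the model to preserve a smooth volume is a different problem, for which a counterexample is given in the preprint \cite{OA}.

These theorems realize the natural extension of an endomorphism, but not the endomorphism itself. The closest one-sided result is due to Kowalski \cite{Ko}: an aperiodic endomorphism has a finite one-sided generator if and only if it is bounded-to-one and $h_T(\mu)=F_T(\mu)<\infty$. So this theory stops where the inverse entropy becomes positive. The difficulty there is that a point of the model must retain information about its past, but only information shared by all its prehistories.

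\medskip
\textbf{Main goals of the paper:}

We solve the realization problem for endomorphisms in the $C^\infty$ category, with the sharp entropy threshold. We then show that the answer changes for maps without critical points and for polynomial maps. The obstruction comes from new invariants which extend the inverse entropy and which detect the \textbf{dimension} of a smooth system.

\medskip
\textbf{Outline of the paper:}

$\bullet$ In \textbf{Section 2} we construct a universal smooth endomorphism.

\begin{theorem}[Smooth Krieger theorem]\label{univ}
For every integer $q\ge2$ there is a $C^\infty$ map
$$f_q:\mathbb T^2\to\mathbb T^2,\qquad f_q(x,y)=(\tau(x),\ \varphi(x)+g(y)),$$
where $\tau$ is a circle covering of degree $q$ and $|g'|\le1/3$, with the following properties. Its topological entropy is $\log q$, and every ergodic endomorphism of entropy less than $\log q$ is isomorphic to $(f_q,\nu)$ for some invariant probability $\nu$.

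Consequently, an ergodic endomorphism has a $C^\infty$ model on a compact manifold if and only if its entropy is finite.
\end{theorem}

The map $f_q$ is a nonlinear relative of Tsujii's solenoidal maps \cite{Ts}. The proof uses markers and codebooks, as in Krieger's theorem. The new requirement is that the code may look only at the future, and yet must be decodable with bounded delay along almost every prehistory.

\smallskip
$\bullet$ In \textbf{Section 3} we study the new invariants. Let $x$ have law $\mu$, and let $\hat x^1,\hat x^2,\ldots$ be prehistories of $x$ which are conditionally independent given $x$, each with law $\hat\mu$. For a partition $\mathcal P$ put $\mathcal P_n(\hat x)=(\mathcal P(x_{-1}),\ldots,\mathcal P(x_{-n}))$. Write $I(x;Y)=H(Y)-H(Y|x)$ for mutual information.

\begin{definition}
The \textbf{$k$-th inverse entropy} of $\mu$ is
$$h^-_{T,k}(\mu)=\sup_{H(\mathcal P)<\infty}\ \limsup_{n\to\infty}\frac1n\, I\big(x;\ \mathcal P_n(\hat x^1),\ldots,\mathcal P_n(\hat x^k)\big).$$
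We put $h^-_{T,\infty}(\mu)=\sup_k h^-_{T,k}(\mu)$.
\end{definition}

For $k=1$ this recovers the inverse entropy (Proposition \ref{basic}). Invariants of the full tree of preimages were studied by Vershik and Gorbulsky \cite{VG} and by Hoffman and Rudolph \cite{HR}; here only $k$ random branches are used. The idea of obstructing smooth models by a growth rate goes back, for $\mathbb Z^k$-actions, to Katok and Thouvenot \cite{KT}.

Call $(f,\mu)$ \textbf{regular} if $f$ is a $C^{1+\alpha}$ map of a $d$-dimensional manifold $M$ for some $\alpha\in(0,1]$, the measure $\mu$ is ergodic, and $\log|\det Df|\in L^1(\mu)$. This is automatic for ergodic measures of $C^{1+\alpha}$ local diffeomorphisms. Let $\lambda_{\min}$ be the smallest Lyapunov exponent and $\chi=\max\{0,-\lambda_{\min}\}$. Let $V(\hat x)\subset T_{x_0}M$ be the sum of the Oseledets spaces of the other exponents. Call $\mu$ \textbf{irreducible} if, for a.e.\ $x$, no nonzero vector lies in $V(\hat x)$ for almost every prehistory $\hat x$ of $x$. For a saddle measure on a surface, this says that the unstable direction depends on the prehistory.

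Fix partitions $\mathcal D_r$ of $M$ into $O(r^{-d})$ sets of diameter at most $r$, such that each ball of radius $r$ meets $O(1)$ atoms. The upper information dimension of $\mu$ is $\dim\mu=\limsup_{r\to0}H(\mathcal D_r)/|\log r|$.

\begin{theorem}\label{formula}
a) If $(f,\mu)$ is regular, then
$$h^-_{f,\infty}(\mu)\le\chi\cdot\dim\mu,$$
and equality holds if $\mu$ is irreducible.

b) If $f:\mathbb R^d\to\mathbb R^d$ is polynomial, then $h^-_{f,\infty}(\mu)<\infty$ for every ergodic invariant probability $\mu$.
\end{theorem}

\begin{corollary}\label{cor}
Let $f$ be a $C^2$ map of a $d$-dimensional manifold and let $\mu$ be ergodic.

a) If $\mu$ is absolutely continuous, then $(f,\mu)$ is regular and $h^-_{f,\infty}(\mu)\le d\,h^-_{f,1}(\mu)$. If moreover $\mu$ is irreducible and has exactly one negative exponent, counted with multiplicity, then $h^-_{f,\infty}(\mu)=d\,h^-_{f,1}(\mu)>0$.

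b) If $d=2$, $f$ has no critical points, and $\mu$ is irreducible with exponents $\lambda^s<0<\lambda^u$, then
$$h^-_{f,\infty}(\mu)=h^-_f(\mu)+h_f(\mu)\,|\lambda^s|/\lambda^u.$$
So $\lambda^s/\lambda^u$ is an isomorphism invariant among such systems.
\end{corollary}

$\bullet$ In \textbf{Section 4} we give two classes of examples. The first shows that the critical points in Theorem \ref{univ} cannot be removed. Let $X=(\{0,1\}^{\mathbb N})^3$ with the uniform product measure $\mu$, where $\mathbb N=\{0,1,\ldots\}$. With $\sigma$ the shift and arithmetic modulo $2$, define
\begin{equation}\label{example}
T(b,c,s)=(\sigma b,\sigma c,s'),\qquad s'_0=c_0,\quad s'_{m+1}=s_m+b_0\,b_{2^m}.
\end{equation}

\begin{theorem}\label{obstr}
The endomorphism \eqref{example} is exact and uniformly two-to-one, and its natural extension is the Bernoulli shift on four equally likely symbols. For every $k$,
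$$h^-_{T,k}(\mu)=k\log2.$$
Hence $T$ has no regular model on any manifold, and no polynomial model in any $\mathbb R^d$.
\end{theorem}

By Ruelle's inequality, an ergodic measure of positive entropy for a smooth circle map is regular. So dimension two is optimal in Theorem \ref{univ}. We do not know whether $C^\infty$ can be replaced there by real-analytic.

\begin{theorem}\label{anosov}
For every $d\ge2$ there is a $C^\infty$ Anosov endomorphism $f$ of $\mathbb T^d$, preserving the Haar measure $m$ and ergodic for it, with $h^-_{f,\infty}(m)=d\,h^-_{f,1}(m)>0$. It has no $C^2$ model with an absolutely continuous measure on a manifold of dimension less than $d$.
\end{theorem}

\section{A universal smooth endomorphism}

We identify a finite-valued function $U$ on $X$ with the partition it defines, and write $h(U)$ for the entropy of the process $(U(x_t))_t$. Put $h=h_T(\mu)$. We use constantly that $x_t$ determines $x_s$ for $s\ge t$. All intervals in this section are intervals of integers.

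\subsection{Towers and markers}
Part (i) below is Rokhlin's lemma for endomorphisms (\cite{HS}).

\begin{lemma}\label{tower}
Let $\mu$ be non-atomic and ergodic, $n\ge1$ and $\vp>0$.
\begin{itemize}
\item[(i)] There is $E\subset X$ such that $E,T^{-1}E,\ldots,T^{-(n-1)}E$ are disjoint and their union has measure greater than $1-\vp$.
\item[(ii)] There is $S\subset X$ such that consecutive visits of a.e.\ orbit to $S$ are $n$ or $n+1$ apart.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $B$ with $0<\mu(B)<\vp/n$, and let $d(x)=\min\{i\ge0:T^ix\in B\}$. Put $E=\{d\in\{n,2n,\ldots\}\}$. Since $d(Tx)=d(x)-1$ when $d(x)>0$, the sets $T^{-i}E$, $0\le i<n$, are disjoint and cover $\{d\ge n\}$.

(ii) By (i) there is a set of positive measure whose visits are at least $n^2+n$ apart. Let $a<b<c$ be consecutive visits to it. Let $t_0$ be the largest $t\le b$ with $t\equiv c\pmod n$, and let $0\le u<n$ satisfy $t_0-u\equiv b\pmod n$. Mark the times $t_0-i(n+1)$ for $0\le i\le u$. The earliest of them exceeds $a$ and is congruent to $b$. Mark also all earlier times in $(a,b]$ congruent to $b$.

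The last mark before $(a,b]$ is the largest time $\le a$ congruent to $b$, so all gaps are $n$ or $n+1$. Whether a time $t\in(a,b]$ is marked depends only on $b-t$ and $c-t$, hence only on $x_t$. This defines $S$.
\end{proof}

\subsection{Coding with bounded delay}
Let $\Sigma=\{0,\ldots,q-1\}^{\mathbb Z}$. A \textbf{test} is a function $\Sigma\to\{0,1\}$ depending on finitely many coordinates. For $Z:X\to\{0,\ldots,q-1\}$ write $\mathbf Z(\hat x)=(Z(x_t))_t\in\Sigma$.

\begin{proposition}\label{coding}
There is a countable family of tests $(\theta_j)$, depending only on $q$, with the following property. For every non-atomic ergodic $(T,\mu)$ with $h<\log q$, there are a measurable function $Z$ and sets $B_j$ generating $\mathcal B$ mod $0$, such that
$$\theta_j(\mathbf Z(\hat x))=\one_{B_j}(x_0)\quad\text{for all $j$ and $\hat\mu$-a.e.\ }\hat x.$$
\end{proposition}

Thus the tests read the past of the code, but their values do not depend on the prehistory.

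\begin{proof}
\textbf{Step 1: the tests.} For $r\ge2$ put $N=r^2+r+1$ and $p=q^{r(r-1)}-3$. An \emph{$r$-word} is a word
$$0^r\,1\,u_1\,1\,u_2\,1\cdots u_r\,1,\qquad u_i\in\{0,\ldots,q-1\}^{r-1}.$$
It has length $N$. For each $r$, identify once and for all the $p+3$ such words with \emph{letters}: a blank, two brackets $\langle$ and $\rangle$, and $p$ digits. A string of letters is \emph{closed} if it begins with $\langle$ and ends with the matching $\rangle$. Its \emph{size} is the number of letters left after deleting its proper closed substrings.

Let $w$ be a finite word over $\{0,\ldots,q-1\}$, and let $r$ be the length of its longest run of zeros. We say that $w$ \emph{announces} $i\ge0$ if $r\ge2$ and $w$ contains a succession of $r$-words, separated by at most one symbol each, which spells a closed string whose size is an odd multiple of $2^i$.

List all tests as $\psi_0\equiv0,\psi_1,\psi_2,\ldots$, where $\psi_i$ depends on the coordinates in $[-K_i,K_i]$. Our family is
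$$\theta_{i,R}(z)=\psi_i(z)\cdot\one\{z_0\cdots z_R\text{ announces }i\},\qquad 0\le i\le R.$$

\smallskip
\textbf{Step 2: the format of the code.} Fix $(T,\mu)$. Since $(\log p)/(N+1)\to\log q$ as $r\to\infty$, we can choose $r$ and positive numbers $\beta_k$ with
$$h<\beta_1\log p,\qquad\sum_{k\ge1}\beta_k<\frac1{N+1}.$$
Take $S$ from Lemma \ref{tower} with gaps $N$ or $N+1$. Call a time $t$ a \emph{slot} if $x_t\in S$. Put $D=\max_{i\le2N+2}K_i$.

We shall construct a measurable function $W$ which assigns a letter to each point of $S$ and an extra symbol to $X\setminus S$. It defines $Z$ as follows. For each slot $t$, write the $r$-word $W(x_t)$ at the times $(t-D-N,\,t-D]$. Write $1$ at all remaining times. The symbol at time $s$ is then a function of $x_{s+D}$, and in particular of $x_s$. No run of zeros is longer than $r$, and the runs of length $r$ occur exactly at the beginnings of the written words. So the process $W$ is recovered from $\mathbf Z$ by a sliding block code depending only on $r$ and $D$.

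The function $W$ is the pointwise limit of functions $W^k$, where $W^0$ is blank on $S$. We pass from $W^{k-1}$ to $W^k$ by writing \emph{codewords of stage $k$}. Each consists of $\langle$, then $m_k-2$ digits, then $\rangle$. It fills $m_k$ slots which are consecutive among the blank slots of $W^{k-1}$. It lies in an interval of $n_k$ times, and different codewords of stage $k$ use disjoint intervals. The sequences $m_k$ and $n_k$ are strictly increasing, and $m_k\le\beta_kn_k$.

The \emph{span} of a codeword is the interval from its first to its last letter. After stage $k$, the span of a codeword of stage $k$ contains no blank, so it receives no later letter. Hence two spans are either disjoint, or the one of earlier stage lies inside the other. It follows that the closed strings in $W$ are exactly the spans of the codewords, and that those of stage $k$ have size $m_k$. Thus $W^k$ is obtained from $W$ by keeping the codewords of size at most $m_k$ and blanking the other slots. This is a sliding block code which depends only on $m_k$ and $n_k$.

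\smallskip
\textbf{Step 3: the induction.} Let $(A_k)$ be a sequence of sets, dense in the measure algebra, in which each term occurs infinitely often. We arrange that:
\begin{itemize}
\item[(a)] $h-h(W^k)<\beta_{k+1}\log p$;
\item[(b)] there is $A_k'$ with $\mu(A_k\triangle A_k')<1/k$ such that $\one_{A_k'}(x_0)$ is a function of finitely many $W^k(x_t)$.
\end{itemize}
By (b) and Step 2, when stage $k$ is finished we can fix an index $i_k$ such that
\begin{equation}\label{decode}
\psi_{i_k}(\mathbf Z(\hat x))=\one_{A_k'}(x_0)\quad\text{a.e.},
\end{equation}
whatever is written at later stages. Put $i_0=0$. We also arrange that:
\begin{itemize}
\item[(c)] $m_k$ is an odd multiple of $2^{i_{k-1}}$.
\end{itemize}

Condition (a) holds for $k=0$. Suppose that $Y=W^{k-1}$ has been constructed. Choose $\delta$ with $h-h(Y)<\delta<\beta_k\log p$. Choose a finite partition $P$ refining $\{A_k,X\setminus A_k\}$ with $h-h(P)<\frac12\beta_{k+1}\log p$. Choose $\vp>0$ with $2\vp<1/k$ and $2\vp\log|P|<\frac12\beta_{k+1}\log p$.

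Let $e^{-J_\ell(x)}$ be the conditional probability of the $P$-name of $x,\ldots,T^{\ell-1}x$, given the $Y$-name of these points. By the Shannon--McMillan--Breiman theorem, $J_\ell/\ell\to h(P\vee Y)-h(Y)<\delta$ a.e. So for large $n$,
\begin{equation}\label{smb}
\mu\Big\{\max_{\ell\le n}J_\ell>\delta n\Big\}<\vp.
\end{equation}
Every interval of $n$ times contains at least
$$\frac n{N+1}-1-\sum_{j<k}(\beta_jn+2m_j)$$
blank slots of $Y$. This exceeds $\beta_kn$ for large $n$. Since $\delta<\beta_k\log p$, for large $n$ there is also an integer $m\le\beta_kn$, larger than the previous sizes and satisfying (c), such that
\begin{equation}\label{room}
p^{m-2}\ge n(n+1)e^{\delta n}.
\end{equation}
Fix such $n=n_k$ and $m=m_k$, and take $E$ from Lemma \ref{tower}(i) for this $n$ and $\vp$.

Call $x$ \emph{accepted} if, for some $1\le\ell\le n$, we have $T^{\ell-1}x\in E$ and $J_\ell(x)\le\delta n$. By \eqref{smb}, the accepted points have measure greater than $1-2\vp$. Let $Q(x)=P(x)$ if $x$ is accepted, and $Q(x)=*$ otherwise.

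Let $b$ be a time with $x_b\in E$. Let $\ell_b\le n$ be the largest $\ell\ge1$ such that $x_{b-\ell+1}$ is accepted, with $\ell_b=0$ if there is none. Given the $Y$-name on $(b-\ell_b,b]$, at most $e^{\delta n}$ of the $P$-names on this interval have conditional probability at least $e^{-\delta n}$. The actual $P$-name is one of them. Let $\kappa_b$ be its lexicographic rank among them.

Write a codeword in the last $m$ blank slots of $Y$ in the interval $(b-2n,b-n]$. If $t^*$ is the last of these slots, the digits of the codeword record the triple
$$(b-t^*,\ \ell_b,\ \kappa_b).$$
There is room for this by \eqref{room}. The intervals for different $b$ are disjoint, because visits to $E$ are at least $n$ apart.

The letter written at time $t$ depends only on $x_t$. Indeed, $x_t$ determines whether $[t+n,t+2n)$ contains a visit $b$ to $E$, and it determines $Y$ from time $t$ on. So it determines whether $t$ receives a letter, and the position of that letter in its codeword. If it does, then $t\le t^*\le b-n$, so $x_t$ determines the whole triple. Hence $W^k$ is a well-defined function on $X$.

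Next, $Q(x_t)$ is a function of the values of $W^k$ in a bounded window around $t$. From these values we recover $Y$ and the nearby codewords of stage $k$. The codewords tell us whether $t\in(b-\ell_b,b]$ for some visit $b$ to $E$. If not, then $Q(x_t)=*$. If so, then $\kappa_b$ and the $Y$-name give the $P$-name on $[t,b]$. From the two names we compute $J_{b-t+1}(x_t)$, and hence $Q(x_t)$.

So (b) holds, with $A_k'$ the set of accepted points of $A_k$. Also
$$h(W^k)\ge h(Q)\ge h(P)-H(P|Q)\ge h(P)-2\vp\log|P|,$$
which gives (a). This completes the induction.

\smallskip
\textbf{Step 4: the values of the tests.} The event that $Z(x_0)\cdots Z(x_R)$ announces $i$ depends only on $x_0$.

Suppose that $R<2N+2$. Then $K_i\le D$, so $\psi_i(\mathbf Z)$ is a function of $x_{D-K_i}$, and hence of $x_0$.

Suppose that $R\ge2N+2$. Then the longest run of zeros in $Z(x_0)\cdots Z(x_R)$ has length $r$, and each $r$-word occurring there is one of the written words. By Step 2 and (c), only the indices $i_k$, $k\ge0$, can be announced. So $\theta_{i,R}(\mathbf Z)$ either vanishes identically, or is a function of $x_0$ by \eqref{decode}.

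Thus every $\theta_{i,R}(\mathbf Z)$ is the indicator of a set $B_{i,R}\subset X$. By ergodicity, codewords of stage $k+1$ occur in the future of a.e.\ point. Therefore $\one_{B_{i_k,R}}\to\one_{A_k'}$ a.e.\ as $R\to\infty$. The sets $A_k'$ are dense in the measure algebra, so the sets $B_{i,R}$ generate $\mathcal B$.
\end{proof}

\subsection{The smooth map}

\textbf{Proof of Theorem \ref{univ}.}
Let $\theta_j$ depend on the coordinates in $[-L_j,L_j]$, where $L_j\ge1$. For $z\in\Sigma$ and $1\le i\le L_j$ put
$$\rho_{j,i}(z)=\theta_j(\sigma^{L_j-i}z).$$
Then $\rho_{j,i}\circ\sigma=\rho_{j,i-1}$ for $i\ge2$, while $\rho_{j,1}(\sigma z)$ depends only on $z_0,\ldots,z_{2L_j}$. List these functions lexicographically as $\rho_1,\rho_2,\ldots$. Let $\mathcal I$ be the set of indices $m$ which come from pairs $(j,1)$. Thus $\rho_m\circ\sigma=\rho_{m-1}$ for $m\notin\mathcal I$.

Choose a $C^\infty$ circle covering $\tau$ of degree $q$, with $\tau'>0$, which equals $2qx$ mod $1$ on $[0,\frac12-\frac1{4q}]$. The map
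$$u(z)=\sum_{t\ge0}z_t(2q)^{-t-1}$$
takes values in this interval and satisfies $\tau\circ u=u\circ\sigma$. It sends distinct cylinders on $[0,L]$ to disjoint compact sets. So for $m\in\mathcal I$ there is a $C^\infty$ function $\Theta_m$ on the circle with $\Theta_m(u(z))=\rho_m(\sigma z)$.

Let $\omega$ be a $C^\infty$ function of period $1$, equal to $0$ on $[0,\frac1{12}]$ and to $1$ on $[\frac14,\frac13]$. For positive integers $a_1<a_2<\cdots$ put
$$\vp_m=4^{-a_m},\qquad\omega_m(y)=\omega\Big(\frac y{4\vp_m}\Big),\qquad v(z)=\sum_m\vp_m\rho_m(z).$$
Each $\omega_m$ has period $1$. Modulo $1$, the number $v(z)/(4\vp_m)$ equals $\rho_m(z)/4$ plus a number in $[0,\frac1{12}]$. Hence $\omega_m(v(z))=\rho_m(z)$. Define
$$\varphi=\sum_{m\in\mathcal I}\vp_m\Theta_m,\qquad g=\sum_{m\notin\mathcal I}\vp_m\,\omega_{m-1}.$$
We choose the $a_m$ successively, so large that the term of index $m$ has $C^m$ norm at most $4^{-m}$. This is possible because $\omega_{m-1}$ does not involve $a_m$. Then $\varphi$ and $g$ are $C^\infty$, and $|g'|\le1/3$. By construction, $\Psi=(u,v):\Sigma\to\mathbb T^2$ satisfies
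$$f_q\circ\Psi=\Psi\circ\sigma.$$
The monotone covering $\tau$ has entropy $\log q$ (\cite{MS}), and $f_q$ contracts the fibres. So Bowen's inequality for factors (\cite{Bo}) gives $h_{\rm top}(f_q)=\log q$.

Let $(T,\mu)$ be non-atomic and ergodic with $h<\log q$, and take $Z$ from Proposition \ref{coding}. Then
$$\rho_{j,i}(\mathbf Z(\hat x))=\one_{B_j}(x_{L_j-i}),\qquad L_j-i\ge0.$$
Hence $\Psi(\mathbf Z(\hat x))=\Phi(x_0)$ a.e.\ for a measurable map $\Phi:X\to\mathbb T^2$, and $\Phi\circ T=f_q\circ\Phi$. Taking $i=L_j$, we see that $\Phi(x)$ determines all the values $\one_{B_j}(x)$. So $\Phi$ is injective mod $0$, and it is an isomorphism onto $(f_q,\Phi_*\mu)$.

If $\mu$ has an atom, then $T$ is a finite cycle. It is realized by the $\Psi$-image of a periodic orbit of the same period. Finally, finite entropy is necessary because Lipschitz maps of compact manifolds have finite topological entropy. \hfill$\square$

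\section{Higher inverse entropies of measures}

\subsection{General properties}
The numbers $h^-_{T,k}(\mu)$ are isomorphism invariants by their definition, and they are non-decreasing in $k$. Refining $\mathcal P$ can only increase the mutual information in that definition. If $m$ is a function of $x$ with finite entropy, then conditional independence gives
\begin{equation}\label{message}
I\big(x;\mathcal P_n(\hat x^1),\ldots,\mathcal P_n(\hat x^k)\big)\le H(m)+k\big[H(\mathcal P_n(\hat x)|m)-H(\mathcal P_n(\hat x)|x)\big].
\end{equation}
Taking $m$ constant, we get $h^-_{T,k}\le k\,h^-_{T,1}$.

Call a partition $\xi$ \textbf{separating} if $H(\xi)<\infty$ and $T$ is injective on its atoms mod $0$. If $\mathcal P$ is separating, then $(x_0,\mathcal P_j(\hat x))$ and $x_{-j}$ determine each other. By the chain rule,
\begin{equation}\label{fold}
H(\mathcal P_n(\hat x)|x)=n\,H(\mathcal P(x_{-1})|x_0)=nF_T(\mu).
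\end{equation}

\begin{proposition}\label{basic}
If a separating partition exists, then $h^-_{T,1}(\mu)=h_T(\mu)-F_T(\mu)$.
\end{proposition}

\begin{proof}
We may restrict the supremum to separating $\mathcal P$. For these, \eqref{fold} gives $\frac1nI(x;\mathcal P_n(\hat x))\to h_T(\mu,\mathcal P)-F_T(\mu)$.
\end{proof}

The next lemma bounds all the higher inverse entropies at once, provided that one short description of $x$ is enough to follow any of its prehistories.

\begin{lemma}\label{criterion}
Let $\xi$ be separating, and let $\mathcal Q_1\le\mathcal Q_2\le\cdots$ be finite partitions generating $\mathcal B$. Suppose that for each $l$ there are finite-valued functions $m_n$ on $X$ with $\limsup_nH(m_n)/n\le C$ and
$$\max_{0\le j<n}H\big(\mathcal Q_l(x_{-j})\,\big|\,m_n(x_0),\,\xi_j(\hat x)\big)\longrightarrow0\quad\text{as }n\to\infty.$$
Then $h^-_{T,\infty}(\mu)\le C$.
\end{lemma}

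\begin{proof}
Let $\mathcal P\ge\xi$ have finite entropy, and let $\vp>0$. By martingale convergence there is $l$ with $H(\mathcal P(x_{-1})|\mathcal Q_l(x_0))<F_T(\mu)+\vp$. For the corresponding functions $m_n$,
\begin{align*}
H(\mathcal P_n|m_n)&=\sum_{j<n}H\big(\mathcal P(x_{-j-1})\,|\,m_n,\mathcal P_j\big)\\
&\le\sum_{j<n}\Big[H\big(\mathcal P(x_{-j-1})\,|\,\mathcal Q_l(x_{-j})\big)+H\big(\mathcal Q_l(x_{-j})\,|\,m_n,\xi_j\big)\Big]\\
&\le n(F_T(\mu)+\vp)+o(n).
\end{align*}
By \eqref{message} and \eqref{fold}, the $\limsup$ in the definition of $h^-_{T,k}$ is at most $C+k\vp$. Now let $\vp\to0$.
\end{proof}

\subsection{Smooth maps}
We use the following lemma of Ma\~n\'e \cite{Ma}. If $\rho:M\to(0,1)$ and $\log\rho\in L^1(\mu)$, then there is a partition $\xi$ of finite entropy with $\operatorname{diam}\xi(x)\le\rho(x)$ a.e. For a regular system, $\log\|(Df)^{-1}\|$ is integrable, because $Df$ is bounded.

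\medskip
\textbf{Proof of Theorem \ref{formula} a): the upper bound.}
Fix $\vp>0$ and put $\phi_b(x)=\log(2\|(Df^b_x)^{-1}\|)$. Since $\frac1\ell\int\phi_\ell\,d\mu\to-\lambda_{\min}$, we can fix $\ell$ with $\frac1\ell\int\phi_\ell\,d\mu<\chi+\vp$. Apply Ma\~n\'e's lemma to
$$\rho(x)=c\Big(1+\max_{b\le\ell}\|(Df_x^b)^{-1}\|\Big)^{-1/\alpha}.$$
If $c$ is small, Taylor's formula in exponential charts gives
\begin{equation}\label{inverse}
d(x,y)\le e^{\phi_b(x)}d(f^bx,f^by)\qquad\text{for }y\in\xi(x),\ 1\le b\le\ell.
\end{equation}
In particular $\xi$ is separating.

Suppose that $\xi_j(\hat y)=\xi_j(\hat x)$ with $j\ge\ell$. For $0\le b<\ell$, go from time $0$ to time $-j$ by one step of length $b$, then by steps of length $\ell$, and then by a last step of length less than $\ell$. Apply \eqref{inverse} to each step, take logarithms, and average over $b$. With $\phi^*=\sum_{b\le\ell}|\phi_b|$, we obtain
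$$\log d(x_{-j},y_{-j})\le\log d(x_0,y_0)+\frac1\ell\sum_{i=\ell}^j\phi_\ell(x_{-i})+\max_{b<\ell}\phi^*(x_{-b})+\phi^*(x_{-j}).$$
For $j<\ell$ we use \eqref{inverse} directly. By Birkhoff's theorem, for a.e.\ $\hat x$ there is $C(\hat x)$ such that, for all $j\ge0$,
\begin{equation}\label{growth}
\xi_j(\hat y)=\xi_j(\hat x)\ \Longrightarrow\ d(x_{-j},y_{-j})\le C(\hat x)\,e^{(\chi+\vp)j}\,d(x_0,y_0).
\end{equation}

Let $m_n(x)$ be the atom of $\mathcal D_{r_n}$ containing $x$, where $r_n=e^{-(\chi+2\vp)n}$. For each possible value of the pair $(m_n(x_0),\xi_j(\hat x))$, select one prehistory $\hat y$ having this value. By \eqref{growth}, $d(x_{-j},y_{-j})\le C(\hat x)e^{-\vp n}$ for $j<n$.

Take increasing finite partitions $\mathcal Q_l$ with null boundaries and with diameters tending to zero. For fixed $l$, the probability that $\mathcal Q_l(x_{-j})\ne\mathcal Q_l(y_{-j})$ tends to zero, uniformly in $j<n$. By Fano's inequality, Lemma \ref{criterion} applies with $C=(\chi+2\vp)\dim\mu$. Now let $\vp\to0$. \hfill$\square$

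\medskip
\textbf{Proof of Theorem \ref{formula} a): the lower bound.}
We may assume that $\chi>0$. Let $E(\hat x)$ be the Oseledets space of $\lambda_{\min}$, so that $T_{x_0}M=E\oplus V$. Let $\gamma>0$ be such that all exponents on $V$ are at least $-\chi+\gamma$. Fix $\eta>0$ and $0<\vp<\min\{\chi/3,\gamma/2\}$.

Take measurable Lyapunov norms $\|v\|'=\max\{\|v_E\|',\|v_V\|'\}$ along prehistories. In these norms, one backward step multiplies lengths by at least $e^{\chi-\vp}$ on $E$, and by at most $e^{\chi-\gamma+\vp}$ on $V$. Define the cones
$$\mathcal C_a(\hat x)=\{v:\|v_E\|'\ge a\|v_V\|'\}.$$

\smallskip
\textbf{Step 1: finitely many cones cover the tangent space.} Suppose that $\bigcap_{i\le k}V(\hat x^i)\ne\{0\}$. By irreducibility and conditional independence, almost surely some later $V(\hat x^i)$ does not contain this intersection. So the intersection is almost surely trivial for large $k$.

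As $a\downarrow0$, the interiors of the cones $\mathcal C_a(\hat x)$ exhaust the complement of $V(\hat x)$. By compactness of the unit sphere, we can therefore fix $k$, $a\in(0,1)$, $C\ge1$ and $\Lambda\subset\widehat M$ with the following properties. On $\Lambda$, the Lyapunov and Riemannian norms differ by a factor at most $C$. With probability greater than $1-\eta$,
\begin{equation}\label{cover}
\hat x^1,\ldots,\hat x^k\in\Lambda\quad\text{and}\quad\bigcup_{i\le k}\mathcal C_a(\hat x^i)=T_xM.
\end{equation}

\textbf{Step 2: a partition adapted to the returns to $\Lambda$.} This device is due to Ma\~n\'e \cite{Ma}. There is a large $K$ such that, for all $R\ge1$ and $|v|\le K^{-R}$, the vector $v'=\exp^{-1}_{f^Rx}f^R\exp_xv$ is defined and satisfies
$$|v'-Df^R_xv|\le K^R|v|^{1+\alpha}.$$
For $\hat x\in\Lambda$, let $R$ be its first return time to $\Lambda$ under $\hat f$, and let $A=(Df^R_{x_0})^{-1}$. For a small $\theta>0$ put
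$$\rho(\hat x)=\min\big\{K^{-R},\ (\theta K^{-R}/\|A\|)^{1/\alpha}\big\}.$$
By Kac's formula, $\log\rho$ is integrable over $\Lambda$. Define a partition $\zeta$ of $\widehat M$ as follows. The complement of $\Lambda$ is one atom. The set $\{e^{-l-1}<\rho\le e^{-l}\}$ is divided according to $\mathcal D_{e^{-l-1}}(x_0)$. As in Ma\~n\'e's lemma, $H(\zeta)<\infty$.

Let $\hat x\in\Lambda$ and $\hat y\in\zeta(\hat x)$. Put $v=\exp_{x_0}^{-1}y_0$ and $v'=\exp_{x_R}^{-1}y_R$. Then $|v|\le\rho(\hat x)$, so $|v-Av'|\le\theta|v|$, and hence $\|v-Av'\|'\le C^2\theta\|v\|'$. The map $A$ sends $\mathcal C_a$ into $\mathcal C_{ae^{\gamma-2\vp}}$, and it expands the $E$-component by at least $e^{(\chi-\vp)R}$. So if $\theta$ is small in terms of $a,C,\gamma,\vp$, then
\begin{equation}\label{cone}
v'\in\mathcal C_a\ \Longrightarrow\ v\in\mathcal C_a\ \text{ and }\ \|v_E\|'\ge e^{(\chi-2\vp)R}\|v'_E\|'.
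\end{equation}

\textbf{Step 3: the names locate the point.} Write $\zeta_n(\hat x)=(\zeta(\hat f^{-i}\hat x))_{1\le i\le n}$. Let $\hat x\in\Lambda$, and let $i(n)$ be the largest $i\le n$ with $\hat f^{-i}\hat x\in\Lambda$. Then $i(n)/n\to1$ a.e.

Suppose that $i(n)\ge1$, that $\zeta_n(\hat y)=\zeta_n(\hat x)$, and that $\exp^{-1}_{x_0}y_0\in\mathcal C_a(\hat x)$. Iterating \eqref{cone} over the visits to $\Lambda$ gives
$$1\ge d(x_{-i(n)},y_{-i(n)})\ge aC^{-2}e^{(\chi-2\vp)i(n)}\,d(x_0,y_0).$$
So $d(x_0,y_0)\le r_n:=e^{-(\chi-3\vp)n}$, for all $n$ larger than a number depending only on $\hat x$.

Let $Y=(\zeta_n(\hat x^1),\ldots,\zeta_n(\hat x^k))$. Let $D(Y)$ be the set of points which have, for each $i\le k$, a prehistory with name $\zeta_n(\hat x^i)$. This set depends only on $Y$ and contains $x$. By \eqref{cover}, for large $n$ its diameter is at most $2r_n$ with probability greater than $1-2\eta$. Hence $H(\mathcal D_{r_n}|Y)\le2\eta d\chi n+O(1)$, and
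$$\limsup_n\frac1nI(x;Y)\ge\limsup_n\frac1n\big[H(\mathcal D_{r_n})-H(\mathcal D_{r_n}|Y)\big]\ge(\chi-3\vp)\dim\mu-2\eta d\chi.$$

It remains to replace $\zeta$ by a finite partition $\mathcal P$ of $M$. We have
$$I(x;Y)\le I\big(x;\mathcal P_n(\hat x^1),\ldots,\mathcal P_n(\hat x^k)\big)+kH(\zeta_n|\mathcal P_n).$$
The natural extension has the same finite entropy as $f$, so $\lim_n\frac1nH(\zeta_n|\mathcal P_n)\le h_f(\mu)-h_f(\mu,\mathcal P)$. This can be made arbitrarily small. Thus $h^-_{f,k}(\mu)\ge(\chi-3\vp)\dim\mu-2\eta d\chi$. Now let $\vp,\eta\to0$. \hfill$\square$

\medskip
\textbf{Proof of Corollary \ref{cor}.}
a) Let $\rho$ be the density of $\mu$. By Sard's theorem and invariance, the critical set has $\mu$-measure zero. By change of variables, the conditional mass of $x$ in its fibre is $1/J(x)$, where
$$J=|\det Df|\cdot\frac{\rho\circ f}{\rho}\ge1.$$
So the coboundary $\log\rho\circ f-\log\rho=\log J-\log|\det Df|$ is bounded below. A measurable coboundary which is bounded below is integrable, with integral zero. Both $\log J$ and $-\log|\det Df|$ are bounded below, so both are integrable. Hence $(f,\mu)$ is regular, and $F_f(\mu)=\int\log J\,d\mu$ is the sum of all the exponents.

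Liu proved in \cite{Li} that, for an absolutely continuous invariant measure of a $C^2$ endomorphism, $h_f(\mu)$ is the sum of the positive exponents. By Proposition \ref{basic},
$$h^-_{f,1}(\mu)=\sum_{\lambda_i<0}|\lambda_i|\ge\chi,$$
with equality if there is exactly one negative exponent. Since $\dim\mu=d$, Theorem \ref{formula} gives both assertions.

b) By the theorems of Shu \cite{S1,S2} and of Qian and Xie \cite{QX}, the measure $\mu$ is exact dimensional, with dimension
$$\frac{h_f(\mu)}{\lambda^u}+\frac{h_f(\mu)-F_f(\mu)}{|\lambda^s|}.$$
Multiply this by $\chi=|\lambda^s|$ and apply Theorem \ref{formula}. Finally $h_f(\mu)>0$, since otherwise $f$ would be invertible mod $0$ and $\mu$ would not be irreducible. \hfill$\square$

\subsection{Polynomial maps}
We use two standard bounds from \cite[Chapters 7 and 14]{BPR}, valid for $s,\delta\ge2$ with a constant $c=c(d)$. First, $s$ polynomials of degree at most $\delta$ on $\mathbb R^d$ have at most $(s\delta)^c$ sign patterns. Second, let a subset of $\mathbb R^{2d}$ be defined by sign conditions on $s$ polynomials of degree at most $\delta$. Then its projection to $\mathbb R^d$ is defined by sign conditions on at most $(s\delta)^c$ polynomials of degree at most $\delta^c$.

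\medskip
\textbf{Proof of Theorem \ref{formula} b).}
Let $e$ be the least dimension of a semialgebraic set of positive measure. Passing to the Zariski closure, we find an irreducible algebraic set $\Gamma_0$ of dimension $e$ and positive measure. The Zariski closure $\Gamma_j$ of $f^j\Gamma_0$ is irreducible, has dimension at most $e$, and has measure at least $\mu(\Gamma_0)$. Distinct sets $\Gamma_j$ meet in dimension less than $e$, hence in null sets. So there are only finitely many of them. Their union $\Gamma$ is forward invariant, and has full measure by ergodicity.

The points with infinitely many preimages in $\Gamma$ form a semialgebraic set of dimension less than $e$, which is null. The finite fibres of $f|_\Gamma$ have bounded cardinality. Ranking the points of each finite fibre lexicographically, we get a finite semialgebraic partition $\xi$ of a set of full measure, with $f$ injective on each atom.

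Let $\mathcal Q_l$ consist of the dyadic cubes of side $2^{-l}$ in $[-2^l,2^l)^d$, together with the complement of this box. For $0\le j<n$, a word $w=(w_1,\ldots,w_j)$ of atoms of $\xi$, and $A\in\mathcal Q_l$, put
$$S_{w,A}=\{f^jy:\ y\in A,\ f^{j-i}y\in w_i\text{ for }1\le i\le j\}.$$
Let $m_n(x)$ list those sets $S_{w,A}$ which contain $x$. A point $x$ and a word $w$ determine at most one $y$. So $m_n(x_0)$ and $\xi_j(\hat x)$ determine $\mathcal Q_l(x_{-j})$.

There are at most $n|\xi|^n|\mathcal Q_l|$ sets $S_{w,A}$. Each is the projection of a subset of $\mathbb R^{2d}$ defined by $O(n)$ polynomials of degree $e^{O(n)}$, with constants depending only on $f$, $d$ and $\xi$. By the two bounds above, $m_n$ takes at most $|\mathcal Q_l|^ce^{Cn}$ values, with $C$ independent of $l$. Lemma \ref{criterion} gives $h^-_{f,\infty}(\mu)\le C$. \hfill$\square$

\section{Classes of Examples}

\subsection{An endomorphism with no regular model}
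The map \eqref{example} resembles a fat baker's transformation in characteristic two. Its quadratic terms allow different prehistories to read independent bits of the distant future.

\medskip
\textbf{Proof of Theorem \ref{obstr}.}
For fixed $b$, the map $(c,s)\mapsto(\sigma c,s')$ is a measure-preserving bijection. So $Tx$ has law $\mu$ and is independent of $b_0$, and the pair $(Tx,b_0)$ determines $x$. Thus $T$ is uniformly two-to-one and $F_T(\mu)=\log2$.

In the natural extension, let $(b_t,c_t)$ be the initial symbols of the first two components of $x_t$. This process is independent and uniform. Given $x_0=(b,c,s)$, the bits $b_{-1},b_{-2},\ldots$ are independent and fair. Iterating \eqref{example} gives
\begin{equation}\label{read}
c_{-j-1}=s_j+\sum_{l=1}^jb_{-l}\,b_{2^{j-l}-l},\qquad j\ge0.
\end{equation}
So the two-sided process $(b_t,c_t)$ determines $s$, and the natural extension is the Bernoulli $4$-shift. Hence $h^-_{T,1}(\mu)=\log2$ and $h^-_{T,k}(\mu)\le k\log2$.

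Fix $L$, and put $u_{j,l}=b_{2^{j-l}-l}$ for $1\le l\le L$. Suppose that $j<n$ and $2^{j-L-1}>n$. Then the index $2^{j-l}-l$ is non-negative, and it differs from $2^{j'-l'}-l'$ for every other pair $1\le l'\le j'<n$. This follows from $|2^m-2^{m'}|\ge2^{m-1}$ for $m\ne m'$. So for these $j$, each $u_{j,l}$ is a coordinate of $x_0$ which appears exactly once in the first $n$ equations \eqref{read}.

\smallskip
\emph{The higher inverse entropies.} Let $\mathcal P$ be the partition according to $(b_0,c_0)$. The names of $k$ prehistories consist of the arrays $B=(b^i_{-l})$ and $C=(c^i_{-l})$, where $1\le i\le k$ and $1\le l\le n$. The array $B$ is independent of $x$, and $C$ is a function of $(x,B)$. So $I(x;B,C)=H(C|B)$.

Let $B_L$ be the $k\times L$ matrix formed by the first $L$ columns of $B$. It has rank $k$ over $\mathbb F_2$ with probability at least $1-2^{k-L}$. Condition on $B$ and on all coordinates of $x$ other than the bits $u_{j,l}$ above. By \eqref{read}, for each admissible $j$,
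$$(c^i_{-j-1})_{i\le k}=\text{const}+B_L\,(u_{j,l})_{l\le L}.$$
When $B_L$ has rank $k$, these vectors are independent and uniform in $\mathbb F_2^k$. There are $n-O(\log n)$ admissible $j$. Hence $h^-_{T,k}(\mu)\ge(1-2^{k-L})\,k\log2$. Letting $L\to\infty$ gives $h^-_{T,k}(\mu)=k\log2$. By Theorem \ref{formula}, there is no regular model and no polynomial model.

\smallskip
\emph{Exactness.} Fix $w$ and $L$. Let $\mathcal J$ be the interval of $w$ consecutive integers starting at $3\cdot2^e$, where $e$ is large. No $j\in\mathcal J$ satisfies $1\le j-(2^m+m)\le L$ for any $m$. So for $j\in\mathcal J$, the terms of \eqref{read} with $l>L$ do not involve $b_{-1},\ldots,b_{-L}$. Given $x_0$ and the bits $b_{-l}$ with $l>L$, we therefore have
$$(c_{-j-1})_{j\in\mathcal J}=\text{const}+U\,(b_{-l})_{l\le L},\qquad U=(u_{j,l})_{j\in\mathcal J,\,l\le L}.$$
The matrix $U$ is a function of $x_0$, and it has rank $w$ with probability at least $1-2^{w-L}$. On this event, $(b_{-j-1},c_{-j-1})_{j\in\mathcal J}$ is conditionally uniform given $x_0$.

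Since $L$ is arbitrary,
$$\liminf_{n\to\infty}\Big\|\,\mathbb E[G\circ\hat T^{-n}\,|\,x_0]-\int G\,d\hat\mu\,\Big\|_1=0$$
for every function $G$ of finitely many $(b_t,c_t)$. By approximation, this holds for every $G\in L^1(\hat\mu)$. For $G=g(x_0)$, the norm equals $\|\mathbb E[g|T^{-n}\mathcal B]-\int g\,d\mu\|_1$. By the reverse martingale theorem, $\bigcap_nT^{-n}\mathcal B$ is trivial. \hfill$\square$

\subsection{Anosov endomorphisms which determine their dimension}

\textbf{Proof of Theorem \ref{anosov}.}
Let
$$A=\begin{pmatrix}3&1\\1&1\end{pmatrix}\oplus2I_{d-2}.$$
This toral endomorphism has degree $2^{d-1}\ge d$, a stable line $\mathbb Re$, and an unstable hyperplane $E^u_A$. Let $\ell_1,\ldots,\ell_{d-1}$ be a basis of the linear forms vanishing on $e$. Choose distinct nonzero points $z_1,\ldots,z_{d-1}\in\ker A\subset\mathbb T^d$, and small disjoint balls $U_i$ around them which avoid $0$.

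Take a divergence-free $C^\infty$ vector field, supported in $\bigcup_iU_i$, which equals $\ell_i(v)e$ at $z_i+v$ for small $v$. Let $\phi_t$ be its flow, and put $f=A\circ\phi_t$ with $t\ne0$ small. Then $f$ is uniformly $2^{d-1}$-to-one for the Haar measure $m$, which it preserves. It is a transitive Anosov endomorphism (\cite{Pr}). The measure $m$ satisfies Pesin's formula (\cite{Li}), so it is the unique SRB measure and is ergodic (\cite{QZ}). It has exactly one negative exponent, and $V(\hat x)=E^u(\hat x)$.

Every point has at least $d$ preimages under $A$, and at most one of them lies in each $U_i$. So $z_i$ has an $f$-prehistory whose earlier points all avoid $\bigcup_jU_j$. Along it the unstable space at $z_i$ is $E^u_A$. As $f(z_i)=0$, this gives a prehistory of $0$ with unstable space
$$A\{v+t\,\ell_i(v)e:\ v\in E^u_A\}.$$
The constant prehistory of $0$ has unstable space $E^u_A$. These $d$ hyperplanes have trivial intersection.

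The space $E^u(\hat x)$ is continuous on the inverse limit, and every finite backward branch has positive conditional probability. So for all $x$ near $0$, no nonzero vector lies in $E^u(\hat x)$ for almost every prehistory. Let $\mathcal R$ be the set of points at which such a vector does exist. Pulling this vector back shows that $f^{-1}\mathcal R\subset\mathcal R$. By ergodicity $m(\mathcal R)=0$, so $m$ is irreducible.

Corollary \ref{cor} a) now gives $h^-_{f,\infty}(m)=d\,h^-_{f,1}(m)>0$. By the same corollary, a $C^2$ model with an absolutely continuous measure in dimension $d'$ would give $h^-_{f,\infty}(m)\le d'\,h^-_{f,1}(m)$. Hence $d'\ge d$. \hfill$\square$

\end{document}
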